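# Newton steps cannot beat the square-root barriers: lower bounds for ℓ₁-regularized least squares and linear programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Newton-type methods for ℓ₁-regularized problems and linear programs solve a sequence of adaptively chosen linear systems. We prove lower bounds on the number of solves, valid for every rule for choosing the systems. For the strongly convex Lasso with condition number $\kappa$, randomized algorithms need $\Omega(\sqrt\kappa\log(1/\varepsilon))$ solves in dimension polynomial in $\kappa/\varepsilon$. Accelerated gradient descent attains this bound without solving any system. In dimension $n$, deterministic algorithms need $\Omega(\min\{\sqrt n,\sqrt\kappa\})$ solves for constant accuracy. They also need $\Omega(\sqrt n)$ solves for linear programs with bounded coefficients at accuracy $1/n$. Thus the $\sqrt n$ iteration count of interior point methods is optimal, up to a logarithm, among deterministic algorithms in this model.

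## 1. Introduction

Fountoulakis and Gondzio [10] proposed a Newton method, pdNCG, for strongly convex ℓ₁-regularized problems. They argued that first-order methods are inherently slow on ill-conditioned problems, and that linear systems involving the Hessian supply the missing information. Their experiments support this, but their worst-case iteration bound is quadratic in the condition number of the smoothed problem.

For a quadratic loss without the ℓ₁ term, one linear solve suffices. We ask how many are needed when the ℓ₁ term is present.

### The model

A *Lasso instance* is
$$F(x)=\varphi(x)+\|x\|_1,\qquad x\in\mathbb R^n,$$
where $\varphi$ is quadratic with Hessian $Q\succ0$ of condition number at most $\kappa$. The algorithm knows a starting point $x^0$, the gradient $\nabla\varphi(x^0)$, and bounds on the spectrum of $Q$. An *$\varepsilon$-solution* is a point $\hat x$ with
$$F(\hat x)-F^*\le\varepsilon\,(F(x^0)-F^*).$$

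In a **Newton query**, the algorithm chooses any matrix $D\succeq0$, any vector $v$, and any affine subspace $\mathcal A$. It receives the exact vectors
$$x=\arg\min_{w\in\mathcal A}\ \tfrac12w^T(Q+D)w-v^Tw\qquad\text{and}\qquad Qx.$$
Queries may depend in any measurable way on earlier answers. All other computation is free.

One query can compute a gradient, solve $(Q+D)x=v$, or solve a system restricted to an active set. The model therefore contains pdNCG with exact solves and any smoothing schedule. It also contains interior point, semismooth Newton and active-set methods, iteratively reweighted least squares, and ADMM. The matrix $D$ need not be diagonal.

For linear programming we use zero-sum games,
$$\operatorname{val}(A)=\max_{x}\min_{y}\ y^TAx,\qquad A\in[-1,1]^{m\times m},$$
where $x,y$ range over the probability simplex. Here a Newton query returns the saddle point of
$$y^TAx-\tfrac12x^TD_1x+\tfrac12y^TD_2y+v_1^Tx+v_2^Ty$$
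over $x\in\mathcal A_1$, $y\in\mathcal A_2$, together with $Ax$ and $A^Ty$. The algorithm chooses $D_1,D_2\succ0$, the vectors, and the affine subspaces. The Newton system of an interior point method has this form.

### Results

In the following statements, $c,C>0$ are absolute constants.

**Theorem 1.** Let $n,\kappa\ge C$. A deterministic algorithm that finds a $1/50$-solution of every Lasso instance of dimension $n$ and condition number at most $\kappa$ needs at least $c\min\{\sqrt n,\sqrt\kappa\}$ Newton queries.

**Theorem 2.** Let $m,1/\varepsilon\ge C$. A deterministic algorithm that computes the value of every $m\times m$ game to additive error $\varepsilon$ needs at least $c\min\{\sqrt m,\varepsilon^{-1/2}\}$ Newton queries.

**Theorem 3.** Let $\kappa,1/\varepsilon\ge C$ and $n\ge(\kappa/\varepsilon)^C$. There is a distribution over Lasso instances of dimension $n$ and condition number at most $\kappa$ with the following property. Every randomized algorithm making at most $c\sqrt\kappa\log(1/\varepsilon)$ Newton queries finds an $\varepsilon$-solution with probability at most $1/10$.

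In particular, randomized algorithms need $n^{\Omega(1)}$ solves for the Lasso at a fixed accuracy, even with polynomial condition number.

### Previous results

*Upper bounds.* Accelerated proximal gradient methods use $O(\sqrt\kappa\log(1/\varepsilon))$ gradients [3, 16]. Hence Theorem 3 is tight up to a constant. On polynomially bounded data, interior point methods use $O(\sqrt n\log(n/\varepsilon))$ solves [17, 18]. Hence Theorem 1, and Theorem 2 at $\varepsilon=1/m$, are tight up to a logarithm. Lee and Sidford [12] replace $n$ by the rank of the constraint matrix, up to logarithms. This gives no gain for general square games.

*Lower bounds for interior point methods.* Todd and Ye [22] proved an $\Omega(n^{1/3})$ bound for long-step primal-dual methods. Deza, Nematollahi and Terlaky [9] proved $\sqrt n/\operatorname{polylog}n$ for methods that follow the logarithmic central path. Their examples have $O(\log n)$ variables, so $O(\log n)$ products reveal the whole matrix. Allamigeon, Gaubert and Vandame [1] proved exponential bounds for path following with any self-concordant barrier, using coefficients of exponential bit length. All these results restrict the trajectory of the algorithm.

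*Oracle lower bounds.* For gradient queries to quadratics, $\Omega(\sqrt\kappa\log(1/\varepsilon))$ is classical in the deterministic case [14, 15]. For the randomized case see Shamir [20] and the earlier works [4, 8]. Matrix-vector lower bounds for games are in [11, 23]. These oracles do not permit solves, and the hard quadratics are minimized by one Newton query. Lower bounds for oracles returning the whole Hessian [2] necessarily use non-quadratic functions.

To our knowledge, no lower bound growing with $n$ or $\kappa$ was known for arbitrary algorithms with Newton queries.

*Scope.* Our bounds count queries, with each right-hand side counted separately. They are not running-time bounds for algorithms that read the entries of the matrix. We do not prove the exponent $1/2$ in $n$ for randomized algorithms, or a randomized version of Theorem 2.

### The idea

Let $f_l,g_l$ be nonnegative vectors with disjoint supports, and put
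$$u_l=f_l+g_l,\qquad z_l=f_l-g_l .$$
We call $(f_l,g_l)$ *layer $l$*, and use this notation throughout. The hard matrix couples $u_{l-1}$ to $z_l$. The nonsmooth part of the problem couples $z_l$ to $u_l=|z_l|$. Together they form a chain like Nesterov's [15].

A linear solve with symmetric inverse $R$ couples $z_l$ to $u_l$ through
$$u_l^TRz_l=f_l^TRf_l-g_l^TRg_l .$$
We make this number vanish, exactly in Section 3 and approximately in Section 4. A solve then advances only a constant number of layers. The actual layers will be nearly nonnegative.

## 2. Preliminaries

Unmarked norms are Euclidean or spectral. We write $\|x\|_Q^2=x^TQx$, and $P_H$ for the orthogonal projector onto $H$.

### Linear queries

Let an unknown symmetric matrix $K$ range over a set $\Omega$. A *linear query* is a tuple $(E,D,a,v)$, with $D$ symmetric and $E^TKE+D$ invertible for all $K\in\Omega$. Its answer is $(\xi,K\xi)$, where $\xi=\xi(K)$ is determined by
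$$\xi=a+E\zeta,\qquad E^TK\xi+D\zeta=v.$$
Both kinds of Newton query are linear queries, with $K=Q$ or $K=\begin{pmatrix}0&A^T\\A&0\end{pmatrix}$.

Define the symmetric matrix $R(K)=E(E^TKE+D)^{-1}E^T$. For $K,K+Y\in\Omega$, subtracting the defining equations gives
$$\xi(K+Y)=\xi(K)-R(K)\,Y\,\xi(K+Y),\qquad (I+R(K)Y)^{-1}=I-R(K+Y)Y. \tag{1}$$
Exchanging the roles of the two matrices shows:
$$\text{if }Y\xi(K)=0,\text{ then }K\text{ and }K+Y\text{ give the same answer.} \tag{2}$$

### A certificate

Our Lasso instances have the form
$$\varphi(x)=\Psi(x)-\mathbf 1^Tx,\qquad \Psi(x)=\tfrac12\|x-x^0\|_Q^2+b^T(x-x^0),\qquad x^0\ge0 .$$

**Lemma 1.** Suppose $\bar x\ge0$ and $s=\nabla\Psi(\bar x)\in[0,2]^n$. Then, for every $x$,
$$F(x)-F^*\ge\tfrac12\|x-\bar x\|_Q^2-s^T\bar x,\qquad F(x^0)-F^*\le\tfrac12\|x^0-\bar x\|_Q^2+s^Tx^0 .$$

*Proof.* Expanding $\Psi$ at $\bar x$ gives
$$F(x)=\Psi(\bar x)-s^T\bar x+\tfrac12\|x-\bar x\|_Q^2+\big[s^Tx+\|x\|_1-\mathbf 1^Tx\big].$$
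The bracket is nonnegative, and equals $s^Tx$ when $x\ge0$. Hence $\Psi(\bar x)-s^T\bar x\le F^*\le\Psi(\bar x)$, and both claims follow. ∎

## 3. Deterministic algorithms

We use one result of Cohen, Lee, Musco, Musco, Peng and Sidford [6, Lemma 1].

> For every matrix $U$ with $d$ columns and every $\alpha>0$, there is a diagonal matrix $S$ with entries in $[0,1]$, at most $d/\alpha$ of them different from $1$, such that the orthogonal projector onto the range of $SU$ has all diagonal entries at most $\alpha$.

**Lemma 2.** Let $\dim H\le d$ and $\alpha\le1/4$, and let $\mathcal I$ be a set of more than $d/\alpha$ coordinates. There is a unit vector $h\perp H$, supported on $\mathcal I$, of the form $h=ae_i+r$ with
$$i\in\mathcal I,\qquad 0\le a\le\tfrac43,\qquad \|r\|_\infty\le2\alpha,\qquad \|r\|^2\le2\alpha .$$

*Proof.* Let the columns of $U$ span the restriction of $H$ to $\mathcal I$. Take $S$ as above, with projector $P$, and choose $i$ with $S_{ii}=1$. The vector
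$$S(I-P)e_i=e_i-SPe_i$$
is orthogonal to $H$, and its $i$th entry is at least $3/4$. Also $|P_{ji}|\le\alpha$ for all $j$, and $\|Pe_i\|^2\le\alpha$. Normalize this vector. ∎

In the next two lemmas the coordinates form one or two *blocks*, each of size $m$. Fix $N\ge2$ with $m\ge80N$, and weights $a_0,\dots,a_{N-1}\in[0,1]$. Assign each index $l$ to a block, and put
$$\delta=160N/m .$$

**Lemma 3.** Layers $l=0,\dots,N-1$ can be chosen online as follows. At step $l$ we are given a subspace $H$ of dimension at most $3N$ and a symmetric matrix $R$. We return orthonormal $f_l,g_l\perp H$, supported on the assigned block, with $f_l^TRf_l=g_l^TRg_l$. For each block and each $k$,
$$\sum_{l\le k}a_lf_l\ge-\delta\mathbf 1,\qquad \sum_{l\le k}a_lg_l\ge-\delta\mathbf 1, \tag{3}$$
where the sums run over the layers in that block.

*Proof.* Put $\alpha=20N/m=\delta/8$. Each vector we return will be a nonnegative *spike* plus a *tail*. Let $c_f,c_g$ be the weighted sums of the tails of the earlier $f$'s and $g$'s in the current block. As in discrepancy algorithms [13], we freeze coordinates where these sums are large. Let $\mathcal I$ consist of the coordinates of the block where both $|c_f|$ and $|c_g|$ are at most $4\alpha$.

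Suppose $|\mathcal I|>m/4$. Apply Lemma 2 three times with $d=5N\ge3N+4$. This gives orthonormal vectors $h_1,h_2,h_3$, supported on $\mathcal I$ and orthogonal to $H,c_f,c_g$. Order them by increasing $h_i^TRh_i$, and set
$$f_l=h_2,\qquad g_l=h_1\cos\vartheta+h_3\sin\vartheta .$$
By the intermediate value theorem, some $\vartheta\in[0,\pi/2]$ gives $g_l^TRg_l=f_l^TRf_l$.

For either vector, the spike has ℓ₁ norm at most $2$. Its tail $r$ satisfies $\|r\|_\infty\le3\alpha$ and $\|r\|^2\le4\alpha$. Since $g_l\perp c_g$ and its spike is supported on $\mathcal I$, its tail satisfies $|r^Tc_g|\le8\alpha$. Thus $\|c_g\|^2$ grows by at most $20\alpha$ in this step. The same holds for $c_f$.

The number of frozen coordinates is therefore at most $2\cdot20N\alpha/(4\alpha)^2=m/8$. So the assumption on $\mathcal I$ always holds. Finally, no entry of $c_f$ or $c_g$ ever exceeds $4\alpha+3\alpha<\delta$ in absolute value. This proves (3). ∎

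The next lemma is a resisting oracle in the sense of [14].

**Lemma 4.** Suppose that $K_0$ and the algorithm's initial information are determined by layer 0. Let $K_l=K_{l-1}+\Delta_l$, where $\Delta_l$ is a prescribed symmetric matrix with range in $\operatorname{span}(u_{l-1},z_l)$. Suppose all $K_l$ lie in $\Omega$.

For every deterministic algorithm making $N-1$ linear queries, there are layers with these properties.

1. All the $f_l,g_l$ are orthonormal, are orthogonal to $\mathbf 1$, and satisfy (3).
2. The first $t$ answers are the same on $K_t,K_{t+1},\dots,K_{N-1}$.
3. The $t$th answer vector $\xi_t$ is orthogonal to $u_t$ and to all layers $l>t$.

*Proof.* Choose layer 0 by Lemma 3, orthogonal to $\mathbf 1$. When query $t$ arrives, compute $\xi'=\xi(K_{t-1})$ and $R=R(K_{t-1})$. Choose layer $t$ by Lemma 3 with this $R$, orthogonal to
$$\mathbf 1,\quad\text{all earlier layers},\quad \xi_1,\dots,\xi_{t-1},\quad \xi',\quad Ru_{t-1}.$$
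These are $3t+2\le3N$ vectors. Answer the query using $K_t$.

By (1), $\xi_t\in\operatorname{span}(\xi',Ru_{t-1},Rz_t)$. The vector $u_t$ is orthogonal to the first two of these by construction. It is orthogonal to the third because
$$u_t^TRz_t=f_t^TRf_t-g_t^TRg_t=0 .$$
This proves property 3. It follows that $\Delta_l\xi_t=0$ for $l>t$, so (2) gives property 2. ∎

### Proof of Theorem 1

Suppose the algorithm makes $T$ queries. Put
$$N=2(T+2),\qquad q=1-\frac1N,\qquad \gamma=\frac{1-q}{q},\qquad \mu=\frac{\gamma}{N}.$$
Use one block of size $n$ and weights $a_l=q^l$. If $T<c\min\{\sqrt n,\sqrt\kappa\}$ and $n,\kappa\ge C$, then $4N^2\le\kappa$ and $\delta^2n\le1/200$.

Define $x^0=0$, $b=\gamma(2\delta\mathbf 1-z_0)-\mu\delta\mathbf 1$, and
$$Q=\mu I+\sum_{l=1}^{N-1}(u_{l-1}-z_l)(u_{l-1}-z_l)^T+(1-q)u_{N-1}u_{N-1}^T .$$
The vectors in the rank-one terms are mutually orthogonal. Thus $\mu I\preceq Q\preceq(\mu+4)I$, and the condition number is at most $4N^2$.

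Treat the output $\hat x$ as query $T+1$, with $\mathcal A=\{\hat x\}$, and pad with arbitrary further queries. Apply Lemma 4 with $K_0=\mu I$. By (2) and property 3, the last term of $Q$ changes no answer. Hence $\hat x\perp f_l$ for all $l\ge N/2$.

Let $\bar f=\sum_lq^lf_l$ and $\bar g=\sum_lq^lg_l$. Orthonormality gives
$$Q\bar f=\mu\bar f+(1-q)(\bar f+\bar g)-\gamma(\bar f-\bar g-z_0)=\gamma z_0+\gamma(1+q)\bar g .$$
Put $\bar x=\bar f+\delta\mathbf 1$. Since $Q\mathbf 1=\mu\mathbf 1$,
$$s=Q\bar x+b=\gamma\big((1+q)\bar g+2\delta\mathbf 1\big).$$
By (3), $\bar x\ge0$ and $s\ge0$. Also $\|s\|_\infty\le2(\sqrt N+\delta)/(N-1)\le2$. Thus Lemma 1 applies. We have
$$s^T\bar x=2\gamma\delta^2n\le\frac\gamma{100},\qquad \|\bar x\|_Q^2=\gamma+\mu\delta^2n\le2\gamma,$$
and
$$\|\hat x-\bar x\|_Q^2\ge\mu\sum_{l=N/2}^{N-1}q^{2l}\ge\frac{\gamma}{2e^2}.$$
Therefore $F(x^0)-F^*\le\gamma$, while
$$F(\hat x)-F^*\ge\gamma\Big(\frac1{4e^2}-\frac1{100}\Big)>\frac\gamma{50}.\qquad ∎$$

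### Proof of Theorem 2

Suppose the algorithm makes $T$ queries. Put $N=T+2$ and $L=\delta m=160N$. If $T<c\sqrt m$ and $m\ge C$, then $\delta L\le1/8$.

Place the even layers in the $x$-block and the odd layers in the $y$-block, all with weight 1. Define
$$A_k=\frac1L\mathbf 1z_0^T-\sum_{\substack{1\le l\le k\\ l\text{ odd}}}z_lu_{l-1}^T+\sum_{\substack{2\le l\le k\\ l\text{ even}}}u_{l-1}z_l^T .$$
(A different chain of outer products is used in [11].) The two sums together have spectral norm at most 2, so $A_k/3$ has entries in $[-1,1]$. By Lemma 4, we can choose the layers so that $A_T/3$ and $A_{T+1}/3$ give the same $T$ answers.

If $k$ is even, take $x=\delta\mathbf 1+\sum_{l\le k,\ l\text{ even}}f_l$. Then $x\ge0$, $\mathbf 1^Tx=L$, and
$$A_kx=\frac1L\mathbf 1+2\sum_{l<k,\ l\text{ odd}}g_l\ \ge\ \Big(\frac1L-2\delta\Big)\mathbf 1 .$$
Hence $\operatorname{val}(A_k)\ge3/(4L^2)$.

If $k$ is odd, take $y=\delta\mathbf 1+\sum_{l\le k,\ l\text{ odd}}f_l$. Then $y\ge0$, $\mathbf 1^Ty=L$, and
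$$A_k^Ty=-2\sum_{l<k,\ l\text{ even}}g_l\ \le\ 2\delta\mathbf 1 .$$
Hence $\operatorname{val}(A_k)\le1/(4L^2)$.

The values of $A_T/3$ and $A_{T+1}/3$ thus differ by at least $1/(6L^2)$. The algorithm errs by at least $1/(12L^2)$ on one of them. This exceeds $\varepsilon$ when $T<c\varepsilon^{-1/2}$ and $1/\varepsilon\ge C$. ∎

## 4. Randomized algorithms

Now the layers must be chosen in advance. We draw them at random and hide them in Gaussian noise. As in [21], we track their overlap with the span of the answers.

We prove two facts about this overlap. Beyond the next layer, one query cannot make it very large (Lemma 9). One layer further on, it then returns to its earlier size (Lemma 10).

### 4.1 The instance

Set
$$\beta=\tfrac1{40},\quad M=\lceil\kappa/\varepsilon\rceil,\quad k=\lfloor\beta\sqrt\kappa/25\rfloor,\quad q=e^{-1/k},\quad \mu=\beta(q^{-1}-q),$$
$$p=M^{-8},\qquad \lambda=(p(1-p))^{-1/2},\qquad \sigma=M^{-12},\qquad m=M^{C_0}.$$
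Then $1/M\le2\beta/k\le\mu\le3\beta/k$.

The symbol $\mathrm{poly}$ denotes $M^{C}$ for an absolute constant $C$ that may change between occurrences but **does not depend on $C_0$**. We first take the integer $C_0$ large, and then require $1/\varepsilon$, and hence $M$, to be large. "With high probability" (w.h.p.) means with failure probability $O(m^{-2})$. A union of $m^{O(1)}$ events of probability $e^{-M}$ is small enough for this.

Split $\mathbb R^{2m}$ into a $+$ block and a $-$ block of size $m$, and let $J=\operatorname{diag}(I,-I)$. For a symmetric matrix $Y$, write $Y_{\rm dg}$ and $Y_{\rm off}$ for its block-diagonal and block-off-diagonal parts. Define the inner-product norm
$$\|Y\|_\sigma^2=\frac m2\big(\|Y_{\rm off}\|_F^2+\sigma^{-2}\|Y_{\rm dg}\|_F^2\big).$$
Let $W$ be a random symmetric matrix with density $\phi(W)\propto\exp(-\frac12\|W\|_\sigma^2)$. Its off-diagonal block has independent $N(0,1/m)$ entries. Its diagonal blocks are smaller by the factor $\sigma$.

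For $l=0,\dots,M-1$, let $f_l,g_l$ be supported on the $+$ block if $l$ is even, and on the $-$ block if $l$ is odd. Their entries there are independent copies of $\lambda(\mathrm{Bernoulli}(p)-p)/\sqrt m$. Write $\operatorname{sym}(x,y)=xy^T+yx^T$, and define
$$\Delta_l=\beta(-1)^{l-1}\operatorname{sym}(u_{l-1},z_l),\qquad K=\mu J+\sum_{l=1}^{M-1}\Delta_l+W .$$

Let $\mathcal G$ be the event that both of the following hold.

- $\|W_{\rm off}\|\le3$ and $\|W_{\rm dg}\|\le3\sigma$.
- Every inner product among the $f_l,g_l$ and $\mathbf 1/\sqrt m$ is within $M^{10}/\sqrt m$ of its expectation.

By the standard Gaussian norm bounds and Hoeffding's inequality, $\mathcal G$ holds w.h.p. On $\mathcal G$, the matrix whose columns are all the $u_l,z_l$ has norm at most 2.

Let $\Omega$ be the open convex set of symmetric matrices
$$K=\begin{pmatrix}K_+&A^T\\A&-K_-\end{pmatrix},\qquad K_\pm\succ\tfrac\mu2I .$$
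For $K\in\Omega$, define the Lasso Hessian $Q$ on vectors $w=(x,r)$ by
$$w^TQw=x^TK_+x+(Ax+r)^TK_-^{-1}(Ax+r).$$
Associate with $w$ the vector $\xi=(x,y)$, where $y=K_-^{-1}(Ax+r)$. This is a linear bijection, and
$$w=(\xi_+,(JK\xi)_-),\qquad Qw=((JK\xi)_+,\xi_-),\qquad \|w\|_Q^2=x^TK_+x+y^TK_-y. \tag{4}$$

On $\mathcal G$ we have $K\in\Omega$, $K_\pm\preceq2\mu I$ and $\|A\|\le4$. Hence $\frac\mu{66}I\preceq Q\preceq\frac{36}\mu I$, and the condition number of $Q$ is at most $2376/\mu^2\le\kappa$.

The vectors $x^0$ and $b$ will be specified in Section 4.5. They depend only on layer 0.

**Lemma 5.** A Newton query to $Q$ is equivalent to a linear query to $K$, with answers related by (4). This linear query satisfies $\|R(K)\|\le2/\mu$ on $\Omega$.

*Proof.* Parametrize $w=(x,r)\in\mathcal A$ injectively by $\tau$, and put $\zeta=(\tau,y)$ and $\xi=(x,y)$. The objective of the query is the maximum over $y$ of
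$$\tfrac12\xi^TK\xi+\big[r^Ty+\tfrac12w^TDw-v^Tw\big].$$
The bracket is a quadratic in $\zeta$ that does not depend on $K$. So the stationarity equations have the form of a linear query.

Consider their homogeneous part with right-hand side $E^Th$. Multiplying by $(\tau,-y)$ gives
$$x^TK_+x+y^TK_-y+w^TDw=h^TJ\xi .$$
Thus $\|\xi\|\le2\|h\|/\mu$. If $h=0$, then $\xi=0$, and the equation for $y$ gives $r=0$, so $\zeta=0$. This proves invertibility and the bound on $R$. ∎

Fix the algorithm's random seed. It is now a deterministic algorithm that knows layer 0 and makes linear queries to $K\in\Omega$. Let $H_t=\operatorname{span}(\xi_1,\dots,\xi_t)$. We always have $t\le M$.

### 4.2 Conditioning on exact solves

Fix $t$ and put $H=H_t$. Let $\mathcal N$ be the space of symmetric matrices that vanish on $H$. By (2), the matrices with the same first $t$ answers as $K$ form the *fiber* $(K+\mathcal N)\cap\Omega$. Define
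$$\omega(K)=\prod_{s\le t:\ \xi_s\notin H_{s-1}}\big|\det(E_s^TKE_s+D_s)\big| .$$

**Lemma 6.** Let $\Gamma\in\mathcal N$ be a measurable function of the first $t$ answers. For every measurable $\psi\ge0$,
$$\int_{K,\,K-\Gamma\in\Omega}\psi(K)\,dK=\int_{K,\,K+\Gamma\in\Omega}\psi(K+\Gamma)\frac{\omega(K+\Gamma)}{\omega(K)}\,dK .$$

*Proof.* Give $K$ any positive density on $\Omega$. We claim that its conditional density on a fiber is proportional to this density times $\omega$. The claim says that Lebesgue measure on $\Omega$ disintegrates into $\omega$ times Lebesgue measure on the fibers. The lemma then follows by translating within each fiber.

We prove the claim by induction on the number of queries. Fix a current fiber and a point $K_0$ in it. Write $K=K_0+Y$ with $Y\in\mathcal N$. For the next query, put $R_0=R(K_0)$.

If $\xi(K)\in H$ at some point of the fiber, then by (2) the answer is constant on the fiber, and nothing changes. Otherwise let $h=Y\xi(K)\in H^\perp$. By (1),
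$$\xi(K)=\xi(K_0)-R_0h,\qquad K\xi(K)=K_0\xi(K)+h .$$
So observing the answer is equivalent to observing $h$. Differentiating $h=Y(\xi(K_0)-R_0h)$ gives
$$(I+YR_0)\,\dot h=\dot Y\xi .$$

The map $\dot Y\mapsto\dot Y\xi$ from $\mathcal N$ to $H^\perp$ is onto, because $\xi\notin H$. This map is the same at all points of a new fiber. The map $I+YR_0$ preserves $H^\perp$ and induces the identity on the quotient. Its determinant on $H^\perp$ is therefore
$$\det(I+YR_0)=\frac{\det(E^TKE+D)}{\det(E^TK_0E+D)} .$$
By the coarea formula, conditioning on $h$ multiplies the density by $|\det(E^TKE+D)|$, up to a factor constant on the new fiber. ∎

Let $\Pi$ be the projection onto the orthogonal complement of $\mathcal N$ with respect to $\langle\cdot,\cdot\rangle_\sigma$. Call a symmetric matrix $\Delta$ *admissible* if it is block-off-diagonal and has nuclear norm $\|\Delta\|_{\rm nuc}\le M^{10}$.

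**Lemma 7.** Let $\Delta$ be admissible and $\Gamma=\Delta-\Pi\Delta$. On $\mathcal G$ we have $K+\Gamma\in\Omega$ and
$$\Big|\log\frac{\omega(K+\Gamma)}{\omega(K)}\Big|\le\mathrm{poly}\cdot\|\Delta\|_{\rm nuc}. \tag{5}$$
If $\Delta$ depends only on the layers, then also
$$\mathbb E\Big[1_{\mathcal G}\exp\big(\langle W,\Pi\Delta\rangle_\sigma-\tfrac12\|\Pi\Delta\|_\sigma^2\big)\Big]\le e^{\mathrm{poly}}. \tag{6}$$

*Proof.* The inequality $\|\Pi\Delta\|_\sigma\le\|\Delta\|_\sigma$ gives
$$\|\Pi\Delta\|_F\le\|\Delta\|_F,\qquad \|(\Pi\Delta)_{\rm dg}\|_F\le\sigma\|\Delta\|_F\le M^{-2}.$$
Hence $K+\Gamma\in\Omega$ on $\mathcal G$.

Put $Y=(\Pi\Delta)_{\rm off}+\sigma^{-2}(\Pi\Delta)_{\rm dg}$. It is Frobenius-orthogonal to $\mathcal N$, so $P_{H^\perp}YP_{H^\perp}=0$ and $\operatorname{rank}Y\le2t$. Since $\Pi\Delta$ is a linear combination of $Y$ and $JYJ$, it has rank at most $4t$. Therefore $\|\Gamma\|_{\rm nuc}\le(1+2\sqrt t)\|\Delta\|_{\rm nuc}$.

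Along the segment from $K$ to $K+\Gamma$, the derivative of each log-determinant is $\operatorname{tr}(R\Gamma)$. Lemma 5 now gives (5).

For (6), condition on the layers and let $\bar K=K-W$. Apply Lemma 6 with $\psi(K)=\phi(K-\bar K-\Delta)$. The left side is at most 1. The right side is at least
$$\mathbb E\Big[1_{\mathcal G}\,\frac{\phi(W-\Pi\Delta)}{\phi(W)}\,\frac{\omega(K+\Gamma)}{\omega(K)}\Big].$$
Now use (5). ∎

We measure overlap with $H$ by the block-diagonal matrix
$$G=(P_H)_{\rm dg}\big((P_H)_{\rm dg}+\sigma^2I\big)^{-1}.$$
It satisfies $0\preceq G\preceq I$ and $\operatorname{tr}G\le2t$. For $x$ supported on one block,
$$\tfrac12\|P_Hx\|^2\le\|x\|_G^2\le\sigma^{-2}\|P_Hx\|^2. \tag{7}$$

**Lemma 8.** If $x$ and $y$ are supported on opposite blocks, then
$$\|\Pi\operatorname{sym}(x,y)\|_\sigma\le2\sqrt m\,\big(\|x\|\,\|y\|_G+\|x\|_G\|y\|\big).$$

*Proof.* Put $x'=Gx$ and $x''=x-x'$, and likewise for $y$. Then $\|x''\|\le\|x\|$ and
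$$\|x'\|^2+\sigma^{-2}\|P_Hx''\|^2=\|x\|_G^2 .$$
Write
$$\operatorname{sym}(x,y)=\operatorname{sym}(x',y)+\operatorname{sym}(x'',y')+Y,\qquad Y=\operatorname{sym}(x'',y'').$$
The first two terms have $\sigma$-norms $\sqrt m\|x'\|\|y\|$ and $\sqrt m\|x''\|\|y'\|$. For the third, $P_{H^\perp}YP_{H^\perp}\in\mathcal N$, so
$$\|\Pi Y\|_\sigma\le\|Y-P_{H^\perp}YP_{H^\perp}\|_\sigma\le\frac{\sqrt m}\sigma\|YP_H\|_F\le\sqrt m\big(\|x\|\|y\|_G+\|x\|_G\|y\|\big).\qquad ∎$$

### 4.3 The effect of one query

With $G$ defined from $H_t$, put
$$\Lambda_{t,j}=m\sum_{l=j+1}^{M-1}\big(\|u_{l-1}\|_G^2+\|z_l\|_G^2\big).$$
Set $\Lambda_{t,j}=\infty$ if $K\notin\Omega$.

The next two lemmas share the following setup. Fix $t$ and $j\ge0$, and condition on layers $0,\dots,j$. Let $\theta$ list the entries of $\sqrt m f_l$ and $\sqrt m g_l$ for $l>j$. These are independent, centered, of variance 1, and take two values at distance $\lambda$. Put
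$$V=\sum_{l>j}\Delta_l,\qquad K^\circ=\mu J+\sum_{l\le j}\Delta_l,\qquad \Gamma=V-\Pi V,\qquad K'=K-\Gamma .$$

The matrices $\pm V$ are admissible. Hence the event $\mathcal E=\{K,K'\in\Omega\}$ contains $\mathcal G$. On $\mathcal E$, the matrices $K$ and $K'$ give the same first $t$ answers. So $H$, $\Pi$, $G$ and the next query are functions of $K'$.

By Lemma 6, the law of $(\theta,K')$ restricted to $\mathcal E$ has density
$$\rho(\theta,K')=\phi(K'-K^\circ-\Pi V)\,\frac{\omega(K'+\Gamma)}{\omega(K')}\,1\{K',K'+\Gamma\in\Omega\} \tag{8}$$
with respect to the product of the prior law of $\theta$ and Lebesgue measure. The argument of $\phi$ here equals $W$.

Call the vectors $u_{l-1},z_l$ with $l>j+1$ *far*. These are the vectors occurring in $\Lambda_{t,j+1}$.

We will use the Hanson–Wright inequality [19]. For independent centered $\theta_i$ with $|\theta_i|\le\lambda$ and any fixed matrix $S$, it states that
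$$\Pr\big(|\theta^TS\theta-\mathbb E\,\theta^TS\theta|>s\big)\le2\exp\Big(-c\min\Big\{\frac{s^2}{\lambda^4\|S\|_F^2},\frac{s}{\lambda^2\|S\|}\Big\}\Big).$$

**Lemma 9.** $\ \Pr\big(\Lambda_{t,j}\le m^{1/4},\ \Lambda_{t+1,j+1}>m^{1/2}\big)=O(m^{-2})$.

*Proof.* Work on $\mathcal G\cap\{\Lambda_{t,j}\le m^{1/4}\}$. Lemma 8 gives
$$\|\Pi V\|_\sigma^2\le\mathrm{poly}\cdot m^{1/4},\qquad \|\Pi V\|_F\le\mathrm{poly}\cdot m^{-3/8}.$$

Compare (8) with the *null law*, under which $K'$ has density $\phi(K'-K^\circ)$ and is independent of $\theta$. The log-likelihood ratio is
$$\langle W,\Pi V\rangle_\sigma+\tfrac12\|\Pi V\|_\sigma^2+\log\frac{\omega(K)}{\omega(K')} .$$
By (5), (6) and Markov's inequality, w.h.p. it is at most $\|\Pi V\|_\sigma^2+\mathrm{poly}\le\mathrm{poly}\cdot m^{1/4}$.

For query $t+1$, put $R'=R(K')$. Let $w$ be the unit vector in the direction of $P_{H^\perp}\xi(K')$, or $0$ if that vector vanishes. Let $U$ have the far vectors as its columns. We claim that w.h.p.
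$$\|U^Tw\|+\|U^TR'u_j\|+\|U^TR'z_{j+1}\|\le\mathrm{poly}\cdot m^{-1/3}. \tag{9}$$

To see this, condition on $K'$ under the null law. The entries of the first two vectors are linear forms in $\theta$, with coefficient norm at most $\mathrm{poly}/\sqrt m$. The entries of the third are quadratic forms with $\|S\|\le\mathrm{poly}/m$ and $\|S\|_F\le\mathrm{poly}/\sqrt m$. All have mean zero. The only entry involving a single layer twice is
$$u_{j+1}^TR'z_{j+1}=f_{j+1}^TR'f_{j+1}-g_{j+1}^TR'g_{j+1},$$
and its mean is zero because $f_{j+1}$ and $g_{j+1}$ have the same law.

By the Hoeffding and Hanson–Wright inequalities, (9) fails with null probability at most $\mathrm{poly}\cdot\exp(-m^{1/3}/\mathrm{poly})$. Multiplying by the likelihood bound $\exp(\mathrm{poly}\cdot m^{1/4})$ proves the claim, for $C_0$ large.

If $\xi_{t+1}\in H$, there is nothing more to prove. Otherwise let $e$ be the unit vector in the direction of $P_{H^\perp}\xi_{t+1}$. By (1), $\xi_{t+1}=\xi(K')-R'\Gamma\xi_{t+1}$. Projecting onto $H^\perp$ and using $\Gamma H=0$ gives
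$$e=aw-P_{H^\perp}R'\Gamma e,\qquad 0\le a\le1+\|R'\Gamma\|\le\mathrm{poly}.$$
Put $V'=V-\Delta_{j+1}$. Rearranging,
$$(I+R'V')e=h,\qquad h=aw+P_HR'\Gamma e-R'\Delta_{j+1}e+R'(\Pi V)e .$$

We bound $U^Th$ term by term. The first and third terms are controlled by (9). The second is controlled by $\|U^TP_H\|\le2m^{-3/8}$, which follows from (7). The fourth is controlled by the bound on $\|\Pi V\|_F$. Thus $\|U^Th\|\le\mathrm{poly}\cdot m^{-1/3}$.

Since $V'$ is block-off-diagonal, $K'+V'\in\Omega$. So (1) gives $e=h-R(K'+V')V'h$. Also $\|V'h\|\le\mathrm{poly}\cdot\|U^Th\|$, because $V'$ is built from the far vectors. Hence $\|U^Te\|\le\mathrm{poly}\cdot m^{-1/3}$. Finally, by (7),
$$\Lambda_{t+1,j+1}\le\sigma^{-2}\big(2\Lambda_{t,j}+m\|U^Te\|^2\big)\le\mathrm{poly}\cdot m^{1/3}\le m^{1/2}.\qquad ∎$$

### 4.4 Restoring the overlap bound

**Lemma 10.** $\ \Pr\big(\Lambda_{t,j}\le m^{1/2},\ \Lambda_{t,j+1}>m^{1/4}\big)\le\mathrm{poly}\cdot m^{-1/4}$.

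*Proof.* Write $\Lambda=\Lambda_{t,j}$ and $\Lambda'=\Lambda_{t,j+1}$. Given $K'$,
$$\Lambda=\theta^TB\theta+m\|u_j\|_G^2,\qquad \Lambda'=\theta^TB'\theta,$$
where $0\preceq B'\preceq B\preceq2I$ and $\operatorname{tr}B\le\mathrm{poly}$. Define the cutoff
$$\chi=\min\big\{1,\ \max\{0,\ 2-m^{-1/4}\sqrt\Lambda\}\big\}.$$
By Markov's inequality, it suffices to prove $\mathbb E[1_{\mathcal E}\chi\Lambda']\le\mathrm{poly}$.

**Step 1: a one-coordinate identity.** This step is in the spirit of Stein's method [5]. Let $\bar\theta_i$ be the conditional mean of $\theta_i$ under (8), given $K'$ and the other coordinates.

Regard $\chi\cdot(B'\theta)_i$ as a function of a real variable $\theta_i$. It is $3B_{ii}$-Lipschitz. Indeed, $|\partial_i\chi|\le m^{-1/4}\sqrt{B_{ii}}$, and $|(B'\theta)_i|\le2m^{1/4}\sqrt{B_{ii}}$ wherever $\chi>0$.

Its conditional covariance with $\theta_i$ is therefore at most $3\lambda^2B_{ii}$. Summing over $i$ gives
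$$\mathbb E[1_{\mathcal E}\chi\Lambda']\le\mathbb E[1_{\mathcal E}\chi\,\bar\theta^TB'\theta]+\mathrm{poly}. \tag{10}$$
In Steps 2 and 3 we work on $\mathcal G\cap\{\chi>0\}$, where $\Lambda\le4\sqrt m$.

**Step 2: linearizing the conditional means.** The matrix $V$ is affine in each single coordinate $\theta_i$. Put
$$V_i=\partial V/\partial\theta_i,\qquad X_i=\langle W,\Pi V_i\rangle_\sigma .$$
Let $e_{(i)}\in\mathbb R^{2m}$ be the coordinate vector at the position of $\theta_i$, and put $\nu_i=m^{-1/2}+\|e_{(i)}\|_G^2$. Then $\nu_i\le2$ and $\sum_i\nu_i^2\le\mathrm{poly}$.

The matrix $V_i$ is a sum of at most two terms $\pm\beta m^{-1/2}\operatorname{sym}(e_{(i)},y)$, where $y$ is a vector occurring in $\Lambda$. By this and Lemma 8,
$$\|V_i\|_{\rm nuc}\le M^4/\sqrt m,\qquad \|\Pi V_i\|_\sigma^2\le\mathrm{poly}\cdot\nu_i .$$

Apply (6) and Markov's inequality to $\pm\ell V_i$, for every $i$ and every integer $1\le\ell\le\sqrt m$. W.h.p., simultaneously for all these choices,
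$$\ell|X_i|\le\tfrac12\ell^2\|\Pi V_i\|_\sigma^2+\mathrm{poly}.$$
Taking $\ell=\lceil\nu_i^{-1/2}\rceil$ gives
$$X_i^2\le\mathrm{poly}\cdot\nu_i,\qquad \sum_iX_i^4\le\mathrm{poly}. \tag{11}$$

Let $\gamma_i$ be the logarithm of the ratio of $\rho$ at the high and low values of $\theta_i$. Switching $\theta_i$ to its other value, with $K'$ fixed, replaces $W$ by $W\mp\lambda\Pi V_i$ and $K$ by $K\pm\lambda(V_i-\Pi V_i)$. By Lemma 7, both values have positive density, and
$$|\gamma_i-\lambda X_i|\le\tfrac12\lambda^2\|\Pi V_i\|_\sigma^2+\mathrm{poly}/\sqrt m\le\mathrm{poly}\cdot\nu_i .$$
Moreover,
$$\bar\theta_i=\lambda\Big(\frac{pe^{\gamma_i}}{1-p+pe^{\gamma_i}}-p\Big),$$
so Taylor's theorem gives $|\bar\theta_i-\gamma_i/\lambda|\le\lambda\gamma_i^2$. With (11), this yields $|\bar\theta_i-X_i|\le\mathrm{poly}\cdot\nu_i$. Hence w.h.p.
$$\|\bar\theta-X\|\le\mathrm{poly}. \tag{12}$$

**Step 3: bounding the far part of $X$.** Change coordinates orthogonally from $\theta$ to the entries of $\sqrt{m/2}\,u_l$ and $\sqrt{m/2}\,z_l$, for $l>j$. Let $a$ index the coordinates of the far vectors. Let $Z_a$ be the derivative of $V$ in coordinate $a$, and put
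$$X'_a=\langle W,\Pi Z_a\rangle_\sigma,\qquad \Sigma_{aa'}=\langle\Pi Z_a,\Pi Z_{a'}\rangle_\sigma .$$
Thus $X'$ is the projection of $X$ onto the far coordinates. The vector $B'\theta$ lies in the span of these coordinates.

Each $Z_a$ equals $\pm\beta\sqrt{2/m}\operatorname{sym}(e,y)$. Here $e$ is a coordinate vector and $y$ is the other far vector in the same $\Delta_l$. Lemma 8 gives $\Sigma_{aa}\le16\beta^2(\|y\|_G^2+\|e\|_G^2\|y\|^2)$. Summing,
$$\operatorname{tr}\Sigma\le16\beta^2\Lambda'+\mathrm{poly}.$$

For any vector $h$, the lower-left block of $\sum_ah_aZ_a$ has the form $\beta\sqrt{2/m}\,(S_1U_1^T+U_2S_2^T)$. Here $\|S_1\|_F^2+\|S_2\|_F^2=\|h\|^2$. The columns of $U_1,U_2$ are signed far vectors, so $\|U_1\|,\|U_2\|\le2$. It follows that $\Sigma\preceq16\beta^2I\preceq I$.

We now use the method of mixtures [7]. For every sign vector $h$, the matrix $\sum_ah_aZ_a$ is admissible. Average (6) over uniform signs and apply Markov's inequality. W.h.p.,
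$$\log\mathbb E_h\exp\big(h^TX'-\tfrac12h^T\Sigma h\big)\le\mathrm{poly}.$$

Let $\tilde X$ be $X'$ with each entry truncated to $[-1,1]$. The product law on signs with mean $\tilde X/3$ has relative entropy at most $\|\tilde X\|^2/9$ with respect to the uniform law. Change to this law and apply Jensen's inequality. The left side above is then at least
$$\tfrac13\|\tilde X\|^2-\tfrac1{18}\|\tilde X\|^2-\tfrac12\operatorname{tr}\Sigma-\tfrac19\|\tilde X\|^2=\tfrac16\|\tilde X\|^2-\tfrac12\operatorname{tr}\Sigma .$$
So $\|\tilde X\|^2\le48\beta^2\Lambda'+\mathrm{poly}$.

Each $X'_a$ has the form $(X_i\pm X_{i'})/\sqrt2$. Thus (11) gives $\|X'-\tilde X\|^2\le\sum_a(X'_a)^4\le\mathrm{poly}$. Therefore w.h.p.
$$\|X'\|\le7\beta\sqrt{\Lambda'}+\mathrm{poly}. \tag{13}$$

**Step 4: conclusion.** We have $\|B'\theta\|\le\sqrt{2\Lambda'}$ and $\beta=1/40$. By (12) and (13), w.h.p. on $\{\chi>0\}$,
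$$\bar\theta^TB'\theta\le\big(7\beta\sqrt{\Lambda'}+\mathrm{poly}\big)\sqrt{2\Lambda'}\le\tfrac12\Lambda'+\mathrm{poly}.$$
The exceptional event has probability $O(m^{-2})$, and on it $\chi|\bar\theta^TB'\theta|\le\mathrm{poly}\cdot m^{3/4}$. Substituting in (10) gives $\mathbb E[1_{\mathcal E}\chi\Lambda']\le\mathrm{poly}$. ∎

On $\mathcal G$ we have $\Lambda_{0,0}=0$. Apply Lemmas 9 and 10 alternately. With probability at least $1-\mathrm{poly}\cdot m^{-1/4}$, we obtain $\Lambda_{t,2t}\le m^{1/4}$. By (7), this implies
$$\|P_{H_t}f_l\|\le m^{-1/3}\qquad\text{for }2t<l<M-1. \tag{14}$$

### 4.5 Proof of Theorem 3

It remains to choose $x^0$ and $b$ so that the solution extends along the chain. For $-1\le l\le M$, put
$$\alpha_l=q^l-(-1)^{M-l}q^{2M-l}.$$
Then $\alpha_M=0$, $\ 0\le\alpha_l\le2q^l$, and $\mu\alpha_l+\beta\alpha_{l+1}-\beta\alpha_{l-1}=0$. Define
$$\bar f=\sum_{l=0}^{M-1}\alpha_lf_l,\qquad \eta=JK\bar f-\beta\alpha_{-1}z_0 .$$
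Since $J\Delta_l=\beta(u_{l-1}z_l^T-z_lu_{l-1}^T)$, the recurrence gives, on $\mathcal G$,
$$\eta=\beta\sum_{l=0}^{M-1}(\alpha_{l-1}+\alpha_{l+1})g_l+JW\bar f+r,\qquad \|r\|_\infty\le\mathrm{poly}/m. \tag{15}$$
The error $r$ comes from the deviation of the layers from orthonormality. Also $\|\bar f\|,\|\eta\|=O(\sqrt k)$.

Set $\delta_1=4M\sqrt{p/m}$ and $\delta_2=2M/\sqrt m$. Every entry of a layer is at least $-2\sqrt{p/m}$. Given the layers, the entries of $W\bar f$ are Gaussian with variance $O(k/m)$, so w.h.p. $\|W\bar f\|_\infty\le M/\sqrt m$. Hence w.h.p.
$$\bar f\ge-\delta_1\mathbf 1,\qquad \eta\ge-\delta_2\mathbf 1 .$$

Take
$$x^0=(\delta_1\mathbf 1,\ \delta_2\mathbf 1),\qquad b=(\delta_2\mathbf 1,\ \delta_1\mathbf 1)-\beta\alpha_{-1}z_0,\qquad \bar x=x^0+(\bar f_+,\ \eta_-).$$
Under (4), the vector $\bar x-x^0$ corresponds to $\xi=\bar f$. Therefore
$$s=\nabla\Psi(\bar x)=(\eta_++\delta_2\mathbf 1,\ \bar f_-+\delta_1\mathbf 1).$$
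Both $\bar x$ and $s$ are nonnegative, and $\|s\|_\infty\le\mathrm{poly}/\sqrt m\le2$. Thus Lemma 1 applies.

Next we check that $s^T\bar x$ and $s^Tx^0$ are $O(M^{-2})$. Expanding them produces four kinds of terms.

- The product $m\delta_1\delta_2$ equals $8M^{-2}$.
- The terms $\delta_1|\mathbf 1^T\eta_\pm|$ are at most $\delta_1\sqrt m\|\eta\|=O(M^{-2})$.
- The terms $\delta_2|\mathbf 1^T\bar f_\pm|$ are at most $\mathrm{poly}/\sqrt m$.
- By (15), $|\bar f^T\eta|\le\mathrm{poly}/\sqrt m+3\sigma\|\bar f\|^2$, because $JW_{\rm off}$ is skew-symmetric.

By (4), $\|\bar x-x^0\|_Q^2\le2\mu\|\bar f\|^2=O(1)$. Lemma 1 therefore gives
$$F(x^0)-F^*=O(1). \tag{16}$$

Suppose the algorithm makes $T\le\frac k8\log(1/\varepsilon)$ queries and outputs $\hat x$. Add the query $\mathcal A=\{\hat x-x^0\}$, and put $t=T+1$. Then $\hat x-x^0$ corresponds to $\xi_t\in H_t$. Let
$$h=k^{-1/2}\sum_{l=2t+1}^{2t+k}f_l .$$
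We have $2t+2k<M$. So for these indices, $\alpha_l\ge q^l/2\ge e^{-3}\varepsilon^{1/4}/2$. Also $\|h\|\le2$. By (14),
$$2\|\xi_t-\bar f\|\ge(h-P_{H_t}h)^T\bar f\ge\tfrac12e^{-3}\varepsilon^{1/4}\sqrt k-\mathrm{poly}\cdot m^{-1/3}.$$
Using (4), $\mu k\ge2\beta$, and Lemma 1, we obtain
$$F(\hat x)-F^*\ge\frac\mu4\|\xi_t-\bar f\|^2-O(M^{-2})\ge c\sqrt\varepsilon .$$
For small $\varepsilon$, this and (16) show that $\hat x$ is not an $\varepsilon$-solution.

The total failure probability of the argument is at most $\mathrm{poly}\cdot m^{-1/4}$. Conditioning the distribution on $\mathcal G$ makes every instance valid. For large $C_0$, the algorithm's success probability is then below $1/10$. This holds for every random seed, and hence for the randomized algorithm.

The instances have dimension $2m\le(\kappa/\varepsilon)^C$. For larger $n$, append known, decoupled coordinates with curvature $\mu$, whose starting and optimal values are zero. Minimizing over these coordinates turns a Newton query to the larger instance into one Newton query to the original. This proves Theorem 3. ∎
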